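\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,hyperref}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}\newcommand{\D}{\mathbb D}
\newcommand{\ii}{\mathrm i}\newcommand{\e}{\mathbf e}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\law}{law}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lemma}[thrm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[thrm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Absolute continuity of the density of states\\ of lattices with discrete disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in every dimension $d\geq2$, the density of states of the Anderson--Bernoulli model on $\Z^d$ is absolutely continuous near the spectral edges. The same holds for every bounded non-constant single-site distribution, and near the top of the spectrum of $\Z^d$ sprinkled with random graphs of bounded size. For some finitely supported distributions, such as the uniform distribution on $\{1,\dots,K\}$ with $K$ large, the density of states is absolutely continuous on the whole real line. These results follow from a general theorem: for $d\geq 2$, a finite-volume criterion for localization implies absolute continuity of the density of states, with no regularity assumption on the disorder.
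\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $B$ be the adjacency operator of $\Z^d$ and let $(V_x)_{x\in\Z^d}$ be bounded i.i.d.\ random variables. The eigenvalues of the Anderson Hamiltonian $H=B+V$ in a large box are distributed according to its \emph{density of states}
\begin{equation}\label{eq:dos}
\nu(\,\cdot\,)=\E\big[\langle\delta_0,\mathbf 1_{(\cdot)}(H)\delta_0\rangle\big].
\end{equation}
A basic question is whether this measure has a density. If $V_0$ has a bounded density then so does $\nu$, by Wegner's estimate \cite{Weg81}. That argument transfers regularity from a single random variable to $\nu$. It says nothing about the simplest model of an alloy, the Anderson--Bernoulli model, in which $V_0$ takes two values. There, any regularity has to be produced by the joint action of infinitely many discrete variables.

In one dimension this may or may not happen. At large coupling the density of states of the Anderson--Bernoulli model is singular \cite{CKM87,MM87}, while Bourgain \cite{Bou14} proved that it has a density in the bulk for certain small algebraic couplings. For $d\geq2$ much less is known. The distribution function of $\nu$ is log-H\"older continuous \cite{CS83}. Imbrie \cite{Imb21} obtained log-H\"older continuity with a large exponent for strong disorder taking many values. Following Bourgain and Kenig \cite{BK05}, localization near the spectral edge was proved for $d=2$ by Ding and Smart \cite{DS20}, for $d=3$ by Li and Zhang \cite{LZ22}, and recently for all $d$ by Li, Liu and Zhang \cite{LLZ26}. The Wegner estimates in these works are also logarithmic in the length of the energy interval. As far as we know, there was no finitely supported non-constant single-site distribution in any dimension $d\geq2$ for which $\nu$ was known to have a nonzero absolutely continuous part.

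The same question arises for random graphs, whose disorder is discrete by nature. Bordenave, Sen and Vir\'ag \cite{BSV17} showed that the density of states of supercritical bond percolation on $\Z^2$ has a continuous part. Knowles and Polzer \cite{KP26} introduced randomly sprinkled graphs, obtained by attaching independent finite graphs to the vertices of a core, and related them to Anderson models with discrete, energy-dependent potentials. For the core $\Z^d$ they located the possible atoms of $\nu$ and bounded its continuous mass from below \cite[Corollaries 2.8 and 2.12]{KP26}. Both works control atoms, and neither distinguishes absolutely continuous from singular continuous mass.

We prove the following for every $d\geq2$; precise statements are in Section \ref{sec:results}.
\begin{enumerate}
\item For every bounded non-constant single-site distribution, $\nu$ is absolutely continuous near the boundary of the spectrum.
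\item For a class of strong disorders that includes finitely supported ones, $\nu$ is absolutely continuous on $\R$.
\item The density of states of the sprinkled lattice has a nonzero absolutely continuous part.
\item More generally, $\nu$ is absolutely continuous wherever a finite-volume criterion for localization holds.
\end{enumerate}

The mechanism is as follows. Consider an eigenvalue whose eigenfunction $\psi$ is localized near the origin. Changing the potential at $x$ moves the eigenvalue by about $\psi(x)^2$, so its law resembles a Bernoulli convolution. At the scale $2^{-n}$, this law is governed by the places where $\psi(x)^2\approx2^{-n}$. In one dimension there are essentially two such places. For $d\geq2$ we find at least $n^{1/4}$ of them, so far apart that their contributions add up independently. Together they make the oscillation of $\nu$ at the scale $2^{-n}$ summable in $n$, in the $L^1$ norm. Unique continuation estimates as in \cite{DS20,LZ22,LLZ26} count the sites where $|\psi|$ \emph{exceeds} a threshold. We need many sites \emph{at} each prescribed level, and we need their contributions not to concentrate on an arithmetic progression. This is the content of Section \ref{sec:smoothing}, which is the main part of the proof.

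Several ideas come from earlier work. Proving absolute continuity by making the oscillation at each scale summable, through a decomposition into conditionally independent summands, is the strategy of Kittle \cite{Kit21,Kit23} for self-similar and Furstenberg measures. The propagation of solutions along lattice diagonals is used in \cite{BLMS22,DS20,LLZ26}. In the preparatory Section \ref{sec:decay} we use multiscale analysis \cite{FS83}, together with Imbrie's idea \cite{Imb21} of breaking up a cluster of eigenvalues by varying one influential site in each new shell; see also \cite{LSZ26}. The probability bounds in these papers do not suffice for our purposes, and we prove the ones we need.

Our method requires localization. It does not decide whether $\nu$ is absolutely continuous in the bulk of the Anderson--Bernoulli spectrum, and it does not show that the density is bounded.

\subsection{The model and basic notations}
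Throughout, $d\geq2$. The following model contains both the Anderson model and the sprinkled lattice. Fix $N\geq1$ and let $\e$ be the first basis vector of $\C^N$. A \emph{configuration} $\omega=(\omega_x)_{x\in\Z^d}$ consists of bounded i.i.d.\ real symmetric $N\times N$ matrices. On $\ell^2(\Z^d;\C^N)$ we define
\[
(H\psi)(x)\coloneqq\omega_x\psi(x)+\sum_{y\sim x}\langle\e,\psi(y)\rangle\,\e,\qquad
\omega_x=\begin{pmatrix}v_x&\varphi_x^*\\ \varphi_x&T_x\end{pmatrix}.
\]
For $N=1$ this is the Anderson model. Let $\mu$ be the spectral measure of $H$ at $\delta_0\e$ and set $\bar\mu\coloneqq\E[\mu]$. The density of states $\nu$ is the average of the expected spectral measures at the $N$ basis vectors over the origin. For $N=1$ we have $\nu=\bar\mu$.

We write $|x|$ for the maximum norm on $\Z^d$. An \emph{$\ell$-cube} is a translate of $\{1,\dots,\ell\}^d$, and a \emph{layer} is a set $\{x_1=j\}$. For a cube $\Lambda$, let $H_\Lambda$ be the restriction of $H$ and let $G_\Lambda(x,y;z)$ be the $N\times N$ blocks of $(H_\Lambda-z)^{-1}$. By the Schur complement formula, their $\e\e$-entries form the matrix
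\begin{equation}\label{eq:schur}
g_\Lambda(z)=(B_\Lambda+V(z)-z)^{-1},\qquad V_x(z)\coloneqq v_x-\langle\varphi_x,(T_x-z)^{-1}\varphi_x\rangle .
\end{equation}

An energy $E$ is \emph{generic} if $\dist(E,\sigma(T_0))$ is almost surely bounded below by a positive constant and $V_0(E)$ is not almost surely constant. For $K\geq2$ and $\kappa\in(0,1)$, a compact interval $I\subset[-K,K]$ is \emph{$(K,\kappa)$-generic} if $\|\omega_0\|\leq K$ almost surely and, for all real $E$ within distance $\kappa$ of $I$,
\begin{equation}\label{eq:generic}
\dist(E,\sigma(T_0))\geq\kappa\ \text{ a.s.},\qquad \inf_{v\in\R}\P\big(|V_0(E)-v|\geq\kappa\big)\geq\kappa .
\end{equation}
Every generic energy has such a neighbourhood, for some $K$ and $\kappa$.

Let $\psi$ be an eigenfunction of $H_\Lambda$ whose eigenvalue $\lambda$ is within distance $\kappa$ of $I$. Then $|\psi(x)|\leq(1+K/\kappa)|\langle\e,\psi(x)\rangle|$, and $\langle\e,\psi\rangle$ lies in the kernel of $B_\Lambda+V(\lambda)-\lambda$. Let $\|\psi\|_j$ be the $\ell^2$ norm of $\langle\e,\psi\rangle$ on the layers $j$ and $j+1$. The equation on a layer $j$ of $\Lambda$ gives
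\begin{equation}\label{eq:transfer}
(CK^2)^{-1}\|\psi\|_{j-1}\leq\|\psi\|_j\leq CK^2\|\psi\|_{j-1},\qquad C=C(d,\kappa).
\end{equation}
The main symbols are listed in Appendix \ref{sec:symbols}.

\section{Results}\label{sec:results}

\subsection{The Anderson model}
Let $N=1$. The almost sure spectrum is $\Sigma=\operatorname{supp}\nu=[-2d,2d]+\operatorname{supp}\law(V_0)$; see \cite{AW15}.

\begin{thrm}\label{thm:edge}
Let $d\geq2$ and let $V_0$ be bounded and not almost surely constant. Then $\nu$ is absolutely continuous on an open neighbourhood of $\partial\Sigma$.
\end{thrm}

This applies to the Anderson--Bernoulli model with any nonzero coupling and any Bernoulli parameter in $(0,1)$, and it includes the edges of spectral gaps. At strong disorder we can treat all energies.

\begin{thrm}\label{thm:strong}
For every $d\geq2$ there are $C_0$ and $K_0$ such that the following holds. If $K\geq K_0$, $|V_0|\leq K$ and
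\[
\sup_{v\in\R}\P(|V_0-v|\leq1)\leq(\log K)^{-C_0},
\]
then $\nu$ is absolutely continuous on $\R$. In particular, this is the case if $V_0$ is uniform on $\{1,\dots,K\}$ and $K$ is large.
\end{thrm}

\subsection{The sprinkled lattice}
As in \cite{KP26}, attach to the vertices $x\in\Z^d$ i.i.d.\ finite graphs $\mathrm G^x$, by joining $x$ to a subset of the vertices of $\mathrm G^x$ that meets every connected component.

\begin{thrm}\label{thm:sprinkled}
Let $d\geq2$, let the attached graphs have bounded size, and let $0<\P(\mathrm G^0\neq\emptyset)<1$. Let $\Sigma$ be the support of the density of states of the sprinkled lattice. This measure is absolutely continuous in a neighbourhood of every generic point of $\partial\Sigma$, and $\max\Sigma$ is such a point. In particular, it has a nonzero absolutely continuous part.
\end{thrm}

Only finitely many energies are not generic in this model. Some exceptions are unavoidable, since eigenvalues of the attached graphs can be atoms \cite[Proposition 2.4]{KP26}.

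\subsection{A finite-volume criterion}
The three theorems above are consequences of one general result.

\begin{mydef}
Let $t\geq1$. The operator $H_\Lambda$ is \emph{$t$-regular} at $z\notin\sigma(H_\Lambda)$ if
\[
\|G_\Lambda(x,y;z)\|\leq e^{t-|x-y|/t}\quad\text{for all }x,y\in\Lambda.
\]
An $\ell$-cube $\Lambda$ is \emph{good} at $E\in\R$ if $H_\Lambda$ is $\ell^{1/3}$-regular at every point of $E+\ii[0,1]$. We denote by $p_\ell(E)$ the probability that an $\ell$-cube is not good at $E$.
\end{mydef}

\begin{thrm}\label{thm:main}
Let $d\geq2$. There are $\gamma=\gamma(d)$ and $L_*=L_*(d,N,\kappa)$ such that the following holds. Let $I$ be $(K,\kappa)$-generic and suppose that
\begin{equation}\label{eq:criterion}
\sup_{E\in I}p_{L_0}(E)\leq L_0^{-\gamma}\quad\text{for some }L_0\geq L_*\vee\log K .
\end{equation}
Then $\nu$ and $\bar\mu$ are absolutely continuous on the interior of $I$. For every compact interval $I'$ in this interior and every $q>0$, the density $\varrho$ of $\bar\mu$ satisfies
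\begin{equation}\label{eq:modulus}
\int_{I'}|\varrho(E+h)-\varrho(E)|\,\mathrm dE=O(|\log h|^{-q})\quad\text{as }h\downarrow0 .
\end{equation}
\end{thrm}

For $d=1$ the whole spectrum is localized and $\nu$ can nevertheless be singular \cite{CKM87,MM87}. The assumption $d\geq2$ enters only in Section \ref{sec:smoothing}.

\section{Eigenvalue separation and decay of the Green function}\label{sec:decay}

In this section we show that eigenvalues created by a small set are unlikely to be close to each other or to a given energy. We then use this to propagate \eqref{eq:criterion} to all large scales. The interval $I$ is $(K,\kappa)$-generic. Constants, and the meaning of ``large'', depend only on $d$, $N$ and $\kappa$.

\begin{lemma}\label{lem:paste}
Let $\ell$ be large and let $\Lambda$ be a cube of side at least $\ell$. If all $\ell$-cubes in $\Lambda$ are good at $E$, then $H_\Lambda$ is $\ell$-regular at every $z$ within distance $e^{-\ell}$ of $E+\ii[0,1]$.
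\end{lemma}
\begin{proof}
Moving the spectral parameter by $e^{-\ell}$ changes the resolvent of a good $\ell$-cube by at most $e^{-\ell/2}$. Every $x\in\Lambda$ lies in an $\ell$-cube $\Lambda'\subset\Lambda$ with $\dist(x,\Lambda\setminus\Lambda')\geq\ell/3$. The resolvent identity for $\Lambda'\subset\Lambda$ shows that a solution of $H_\Lambda\psi=z\psi$ satisfies $|\psi(x)|\leq e^{-2}\max|\psi|$, so that $\psi=0$. It also gives
\[
\|G_\Lambda(x,y)\|\leq2e^{\ell^{1/3}}\mathbf 1_{\{|x-y|\leq\ell\}}+e^{-2}\max_{|x'-x|\leq\ell}\|G_\Lambda(x',y)\| .
\]
Multiply by $e^{|x-y|/\ell}$ and take the maximum over $x$.
\end{proof}

\subsection{Separation of eigenvalues}
Set $m\coloneqq3d+14$ and let $t\geq\log K$ be a large integer. Let $\Lambda$ be a cube of side at least $t^m$ with $|\Lambda|\leq e^t$, and let $\Xi\subset\Lambda$ satisfy $1\leq|\Xi|\leq t/N$. Let $\D_0$ be the closed disc with centre $E\in I$ and radius $\rho_0\in[e^{-t},\kappa]$.

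For $k\geq1$, let $U_k$ consist of the sites of $\Lambda$ whose first coordinate is within $kt^5$ of the first coordinate of a site of $\Xi$. Let $\omega'$ be an independent copy of $\omega$. On $\Lambda$ we consider the operators
\begin{equation}\label{eq:hybrid}
H^k:\ \omega\text{ on }U_k,\ \ \omega'\text{ elsewhere};\qquad\quad
\tilde H^k:\ \omega\text{ on }U_k\setminus\Xi,\ \ \omega'\text{ elsewhere},
\end{equation}
with resolvents $G^k$ and $\tilde G^k$. For large $k$ we have $H^k=H_\Lambda$. Let $\mathcal G_k$ be the event that $\tilde H^k$ is $t$-regular on $\D_0$, and let $\mathcal G\coloneqq\bigcap_k\mathcal G_k$. The \emph{levels} of an operator are its eigenvalues, with multiplicity, together with one additional point at $E$.

\begin{prop}\label{prop:sep}
Conditionally on $\omega|_\Xi$, the probability that $\mathcal G$ holds and that two levels of $H_\Lambda$ in $[E-\rho_0/2,E+\rho_0/2]$ are within distance $e^{-t^m}$ is at most $e^{-t^2}$.
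\end{prop}

\begin{proof}
We reveal $\omega$ on $U_1,U_2,\dots$ and enclose the levels in discs that they can no longer leave. At each step we try to split one disc. Let $\mathcal F_k\coloneqq\sigma(\omega',\omega|_{U_k})$, let $Q_k$ be the projection onto the sites of $\Lambda\setminus U_k$, and set $\varepsilon\coloneqq e^{-t^3}$.

We begin with three observations. First, $W_\Xi\coloneqq H^k-\tilde H^k$ is supported on $\Xi$ and has rank at most $t$. Hence, on $\mathcal G_k$, at most $t+1$ levels of $H^k$ lie in $\D_0$. Second, on $\mathcal G_k$, if $z\in\D_0$ and $(\tilde H^k-z)\psi=0$ outside $\Xi$, then
\begin{equation}\label{eq:tail}
|\psi(x)|\leq e^{Ct-\dist(x,U_j)/t}\|Q_j\psi\|\qquad(j\geq1,\ x\notin U_j).
\end{equation}
Indeed, if $\chi$ is the indicator of $\{\dist(\cdot,U_j)\geq2\}$, then $\chi\psi=\tilde G^k[\tilde H^k,\chi]Q_j\psi$.

Third, given at most $t+1$ real points and $R>0$, there are disjoint closed discs of a common radius $\rho\in[Re^{-Ct^2},R/100]$, centred at some of the points, such that every point is within $\rho/4$ of a centre. To see this, choose $\rho$ among the numbers $100^{-i}R$ so that no distance between two points lies in $[\rho/4,4\rho]$. We call these discs an \emph{$R$-cover}.

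\emph{Step 1: settled points.} Call $z\in\D_0$ \emph{$k$-settled} if it is not a level of $H^k$ and
\[
\|Q_k(G^k-\tilde G^k)(z)Q_k\|\leq\varepsilon .
\]
Assume $\mathcal G_k\cap\mathcal G_{k+1}$. We drop the index $k$ and replace the index $k+1$ by a prime. The operator $W\coloneqq H'-H=\tilde H'-\tilde H$ satisfies $W=QWQ$. On the range of $Q$, the operator $1+W\tilde G$ has the inverse $1-W\tilde G'$, of norm at most $e^{Ct}$. If $z$ is $k$-settled, it follows that $1+WG$ is invertible there with the same kind of bound, so that $z\notin\sigma(H')$. Comparing $G'=G(1+WG)^{-1}$ with the same formula for $\tilde G'$ gives the first of the bounds
\begin{equation}\label{eq:settled}
\|Q(G'-\tilde G')Q\|\leq e^{Ct}\varepsilon,\qquad\|Q'(G'-\tilde G')Q'\|\leq\varepsilon/10 .
\end{equation}
The second follows from \eqref{eq:tail}, applied to vectors in the range of $(G'-\tilde G')Q$. Thus $z$ is $(k+1)$-settled.

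A disc with real centre $c$ and radius $\rho$ is \emph{$k$-settled} if every $z$ with $\rho/2\leq|z-c|\leq\rho$ is $k$-settled. Such a disc contains equally many levels of $H$ and of $H'$. Indeed, with determinants on the right taken on the range of $Q$,
\[
\frac{\det(H'-z)}{\det(H-z)}=\det(1+W\tilde G)\,\det\big(1+(1-W\tilde G')W(G-\tilde G)\big).
\]
The first factor has no zeros or poles in $\D_0$. The second has winding number zero along the boundary circle, because there the perturbation of the identity has norm less than one.

\emph{Step 2: the initial discs.} On $\mathcal G_1$, the identity $G^1-\tilde G^1=-\tilde G^1(W_\Xi-W_\Xi G^1W_\Xi)\tilde G^1$ shows that every $z\in\D_0$ at distance at least $e^{-t^3}$ from the levels of $H^1$ is $1$-settled. Take a $\rho_0$-cover of the levels in $\D_0$, and keep the discs with centre within $3\rho_0/4$ of $E$. They are $1$-settled, and so is every point of $[E-\rho_0/2,E+\rho_0/2]$ outside them. By Step 1, on $\mathcal G$ they contain all levels of $H_\Lambda$ in this interval.

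\emph{Step 3: the tail of a cluster.} Let $k\leq t^{3d+5}$. Condition on $\mathcal F_k$, assume $\mathcal G_k$, and let $\D$ be a $k$-settled disc, with centre $c$ and radius $\rho$, that contains $j\geq2$ levels. Let $P$ and $P'$ be the spectral projections of $H$ and $H'$ onto $\D$, and set $\tau\coloneqq\|QP\|^2$. We claim that
\begin{equation}\label{eq:tau}
\exp(-t^{m-1})\leq\tau\leq\varepsilon\rho .
\end{equation}
The upper bound follows by integrating $Q(G-\tilde G)Q$ over $\partial\D$. For the lower bound, take a normalized eigenfunction $\psi$ in the range of $P$. Since $\psi=-\tilde GW_\Xi\psi$, its norm on $\Xi$ is at least $e^{-Ct}$. The set $U_k$ consists of at most $Ct^{3d+11}$ layers, so any layer of $\Lambda$ is within distance $Ct^{3d+11}$ of two consecutive layers of $\Lambda\setminus U_k$. Now apply \eqref{eq:transfer}.

The function $\Delta(z)\coloneqq Q\big(G(z)(1-P)-\tilde G(z)\big)Q$ is analytic in $\D$, and it is the Cauchy integral of $Q(G-\tilde G)Q$ over $\partial\D$. Assume $\mathcal G_{k+1}$, and define $\Delta'$ in the same way from $G'$, $P'$, $\tilde G'$ and the same $Q$. By \eqref{eq:settled},
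\begin{equation}\label{eq:Delta}
\|\Delta(z)\|+\|\Delta'(z)\|\leq e^{Ct}\varepsilon,\qquad\|Q'\Delta'(z)Q'\|\leq\varepsilon/2\qquad\text{for }|z-c|\leq3\rho/4 .
\end{equation}
Let $H\psi=\lambda\psi$ with $\lambda\in\D$ and $\|\psi\|=1$. From $(H'-\lambda)\psi=W\psi$ we get $Q\psi=QP'\psi+Q(\tilde G'(\lambda)+\Delta'(\lambda))W\psi$. Solving for $Q\psi$ gives
\begin{equation}\label{eq:compare}
Q\psi=(1+Q\tilde G(\lambda)W)QP'\psi+O(e^{Ct}\varepsilon\|Q\psi\|).
\end{equation}
The same holds with the roles of $H$ and $H'$ exchanged, and therefore
\begin{equation}\label{eq:tauprime}
\|QP'\|^2\leq e^{Ct}\tau .
\end{equation}
Choose $\psi$ and $x_0\notin U_k$, measurably with respect to $\mathcal F_k$, such that $|\psi(x_0)|^2\geq e^{-Ct}\tau$. By \eqref{eq:tail} we have $\dist(x_0,U_k)\leq Ct^2$. Hence the $\mathcal F_k$-measurable set
\[
\mathcal X\coloneqq\{x\in\Lambda\setminus U_k:|x-x_0|\leq t^3\}
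\]
lies in $U_{k+1}$. Evaluate \eqref{eq:compare} at $x_0$. By regularity and \eqref{eq:tauprime}, the sites outside $\mathcal X$ contribute at most $e^{Ct-t^2}\sqrt\tau$. Thus some normalized eigenfunction of $H'$ in the range of $P'$ has modulus at least $e^{-Ct}\sqrt\tau$ at a site of $\mathcal X$, and so does its $\e$-component. We conclude that, on $\mathcal G_{k+1}$,
\begin{equation}\label{eq:site}
\|P'\delta_x\e\|^2\geq e^{-Ct}\tau\quad\text{for some }x\in\mathcal X .
\end{equation}

\emph{Step 4: splitting the cluster.} Set $\sigma\coloneqq\tau e^{-t^2}$. Let $\mathcal A$ be the event that $\mathcal G_{k+1}$ holds and the levels of $H'$ in $\D$ have diameter at most $\sigma$. We claim that
\begin{equation}\label{eq:success}
\P(\mathcal A^c\mid\mathcal F_k)\geq t^{-3d-1}.
\end{equation}
Take a configuration in $\mathcal A$, a level $\lambda\in\D$ of $H'$, and $x$ as in \eqref{eq:site}. Write $w\coloneqq\|P'\delta_x\e\|^2$. Resample $\omega_x$, call the new operator $H''$, and let $v(z)$ be the change of $V_x(z)$. With probability at least $\kappa$ we have $|v(\lambda)|\geq\kappa$, and then $|v(z)|\geq\kappa/2$ for $|z-\lambda|\leq10\sigma$. On each of the circles $|z-\lambda|=4\sigma$ and $|z-\lambda|=10\sigma$, the bounds \eqref{eq:Delta} and \eqref{eq:site} give
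\[
\Big|\frac1{v(z)}+g'(x,x;z)-\frac w{\lambda-z}\Big|\leq\frac{w}{3|\lambda-z|}+e^{Ct}<\frac w{|\lambda-z|},
\]
where $g'$ denotes the $\e\e$-entry of $G'$. Hence $1+vg'(x,x)$ has winding number $-1$ along both circles. Up to a factor without zeros or poles in $\D_0$, this function is $\det(H''-z)/\det(H'-z)$. So $H''$ has exactly $j-1\geq1$ levels inside each circle. If the new configuration lies in $\mathcal G_{k+1}$, then $H''$ has $j$ levels in $\D$ by Step 1, and their diameter is at least $6\sigma$. In either case the new configuration is not in $\mathcal A$. Resampling preserves the conditional law, so $\kappa\P(\mathcal A\mid\mathcal F_k)\leq|\mathcal X|\,\P(\mathcal A^c\mid\mathcal F_k)$. This proves \eqref{eq:success}.

On $\mathcal G_{k+1}\setminus\mathcal A$, let $R>\sigma$ be the diameter of the levels of $H'$ in $\D$, and take an $R$-cover of them. It consists of at least two discs, of radius $\rho'\geq\tau e^{-Ct^2}$, contained in $\{|z-c|\leq3\rho/4\}$. These discs are $(k+1)$-settled. Indeed, \eqref{eq:tail} and \eqref{eq:tauprime} give $\|Q'P'\|^2\leq e^{-t^4}\tau$, so that on their outer annuli
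\[
\|Q'(G'-\tilde G')Q'\|\leq4e^{-t^4}\tau/\rho'+\varepsilon/2\leq\varepsilon .
\]

\emph{Step 5: conclusion.} Start with the discs of Step 2. At time $k$, stop if $\mathcal G_k$ fails or if every disc contains only one level. Otherwise choose a disc with at least two levels, and replace it by its cover if $\mathcal G_{k+1}\setminus\mathcal A$ occurs. All other discs stay settled and keep their number of levels. There can be at most $t$ replacements. By \eqref{eq:success} and a binomial tail bound, the procedure stops by time $t^{3d+5}$ with probability at least $1-e^{-t^2}$. If it does and $\mathcal G$ holds, then the levels of $H_\Lambda$ in question lie in the inner halves of distinct disjoint discs. By \eqref{eq:tau}, all radii exceed $2e^{-t^m}$.
\end{proof}

\subsection{Propagation to large scales}
Set $\alpha\coloneqq3(d+2)m+1$, $\gamma\coloneqq4d\alpha^2$ and $\beta\coloneqq1/(4\alpha^2)$.

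\begin{prop}\label{prop:msa}
If $L_*$ is large and \eqref{eq:criterion} holds, then $p_L(E)\leq e^{-L^\beta}$ for all $E\in I$ and $L\geq L_0^\alpha$.
\end{prop}
\begin{proof}
Let $\ell\geq L_0$ satisfy $p_\ell(E)\leq\ell^{-\gamma}$, and let $\ell^\alpha\leq L\leq\ell^{2\alpha^2}$. We show that $p_L(E)\leq3e^{-\ell}$. This is at most $e^{-L^\beta}\leq L^{-\gamma}$, so the proposition follows by induction on $L$, taking $\ell=L_0$ or $\ell=\lfloor L^{1/\alpha}\rfloor$.

Divide $\Lambda=\{1,\dots,L\}^d$ into cells along the grid of mesh $\ell$. A \emph{hybrid} is a configuration that agrees on each cell with $\omega$ or with $\omega'$. A cell is \emph{bad} if some $\ell$-cube in $\Lambda$ that meets it is not good for some hybrid. This has probability at most $C\ell^{d-\gamma}$ and depends only on boundedly many neighbouring cells. Hence there are more than $\ell$ bad cells with probability at most $(CL^d\ell^{d-\gamma})^{c\ell}\leq e^{-\ell}$. The event $\mathcal G'$ that all $\ell$-cubes in $\Lambda$ are good for $\omega'$ is independent of $\omega$ and has probability at least $1/2$.

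Suppose that $\mathcal G'$ holds and that all bad cells lie in a nonempty union $\Xi$ of at most $\ell$ cells. Every $\ell$-cube either lies in $\Xi$ or meets a cell that is not bad. So all $\ell$-cubes are good for every hybrid that equals $\omega'$ on $\Xi$. With $t\coloneqq\ell^{d+2}$ and $\rho_0\coloneqq e^{-\ell}$, each $\tilde H^k$ comes from such a hybrid, and $\mathcal G$ holds by Lemma \ref{lem:paste}. By Proposition \ref{prop:sep} and a union bound over $\Xi$, we then have $\dist(E,\sigma(H_\Lambda))\geq e^{-t^m}$ outside an event of probability $L^{d\ell}e^{-t^2}$.

We check that $\Lambda$ is then good. Let $z\in E+\ii[0,1]$ and $G=G_\Lambda(z)$, so that $\|G\|\leq e^{t^m}$. We claim that
\begin{equation}\label{eq:msa}
\|G(x,y)\|\leq\exp\big(3t^m-|x-y|/(3t\ell)\big).
\end{equation}
This is clear if $|x-y|\leq100t$. Otherwise, since $|\Xi|\leq t$, there is a cube centred at $x$ and not containing $y$ whose boundary edges are at distance at least $|x-y|/(3t)-2$ from $\{x\}\cup\Xi$. If $\chi$ is its indicator, then $G(x,y)=(G[H_\Lambda,\chi]G)(x,y)$. In the first factor insert $G=\tilde G-GW_\Xi\tilde G$, where $\tilde G$ is the resolvent of the $\ell$-regular operator $H_\Lambda-W_\Xi$. This gives \eqref{eq:msa}. As $3t^m\leq L^{1/3}$, the cube $\Lambda$ is good. Altogether $p_L(E)\leq2(e^{-\ell}+L^{d\ell}e^{-t^2})\leq3e^{-\ell}$.
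\end{proof}

\section{Smoothing by many separated blocks}\label{sec:smoothing}

In this section and the next we assume the hypotheses of Theorem \ref{thm:main}, and constants may depend on all of its data. We let $n\to\infty$ and set
\begin{equation}\label{eq:scales}
\Lambda\coloneqq[-n^{2/\beta},n^{2/\beta}]^d\cap\Z^d,\qquad\ell\coloneqq2\lceil(\log n)^{2/\beta}\rceil,\qquad s\coloneqq\ell^4,\qquad S\coloneqq\ell^8 .
\end{equation}
Then $|\Lambda|\leq e^\ell$, and $p_\ell(E)\leq e^{-(\log n)^2}$ on $I$. A quantity is \emph{negligible} if it is $O(n^{-q})$ for every $q$, uniformly in all other choices. An event is \emph{likely} if its complement has negligible probability. We fix an even Schwartz function $\phi$ with $\hat\phi=1$ on $[-1,1]$ and $\operatorname{supp}\hat\phi\subset[-2,2]$. We write $\phi_\eta\coloneqq\eta^{-1}\phi(\cdot/\eta)$, and similarly for other functions. The function $f\coloneqq\phi_{1/2}-\phi$ has Fourier support in $\{1\leq|\xi|\leq4\}$.

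For the rest of this section, the configuration is deterministic on a slab $\{|x_1|\leq r\}$, with values in the support of $\omega_0$, and i.i.d.\ outside it. We fix $E,\lambda\in I$ with $|E-\lambda|\leq e^{-\ell}$, and a real vector $u\in\ell^2(\Lambda)$ with
\[
\operatorname{supp}u\subset\{|x|\leq n^2,\ |x_1|\leq r+1\},\qquad\|u\|\leq e^{2\sqrt n}.
\]
We abbreviate $V=V(\lambda)$ and set
\[
g\coloneqq g_\Lambda(\lambda),\qquad\psi\coloneqq gu,\qquad X\coloneqq\langle u,gu\rangle,
\]
with $g\coloneqq0$ if the inverse does not exist. A configuration is \emph{good} if all $\ell$-cubes in $\Lambda$ are good at $E$. In that case $|g(x,y)|\leq e^{\ell-|x-y|/\ell}$ by Lemma \ref{lem:paste}, and $|\psi(x)|<1$ for $|x|>2n^2$.

\begin{prop}\label{prop:smooth}
Suppose that, with probability at least $1-e^{-(\log n)^{3/2}}$, the configuration is good and $\max_{|x_1|>r}|\psi(x)|\geq e^{\sqrt n}$. Then $\|\law(X)*f\|_{L^1}$ is negligible.
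\end{prop}

The proof has three parts. We find many separated blocks on which $\psi$ is neither too large nor too small. We show that resampling one of them makes $e^{\ii\xi X}$ fluctuate. Finally, we resample many of them at once. All blocks lie in
\[
\Gamma\coloneqq\{x:|x|\leq3n^2,\ |x_1|\geq r+n^{1/3}/2\}.
\]
Within distance $n^{1/4}$ of $\Gamma$ the configuration is random and $u$ vanishes.

\subsection{Level sets}
We use the coordinates $x=(a,b,y)$, where $a=x_1+x_2$, $b=x_1-x_2$ and $y=(x_3,\dots,x_d)$. We set $[x]\coloneqq|a|\vee|b|=|x_1|+|x_2|$. For $d=2$ the coordinate $y$ is absent. If a function $\zeta$ satisfies $(B+V-\lambda)\zeta=0$ at $(a,b,y)$, then
\begin{equation}\label{eq:diag}
|\zeta(a-1,b-1,y)+\zeta(a-1,b+1,y)|\leq C\max_{\pm,\ |y'-y|\leq1}\big(|\zeta(a+1,b\pm1,y)|+|\zeta(a,b,y')|\big).
\end{equation}
This relation allows a solution to drop abruptly to zero across a diagonal. The next lemma shows that $\psi$ is unlikely to do so. As a result, we can move towards any target in the plane while losing only a polylogarithmic factor per step.

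\begin{lemma}\label{lem:steer}
The following event is likely. For all $x\in\Gamma$ and $w\in\Z^d$ there is $x'\in\Lambda$ with
\begin{equation}\label{eq:steer}
[x'-w]\leq([x-w]-1)\vee5s,\qquad|y'-y|\leq4,\qquad|\psi(x')|\geq s^{-6}|\psi(x)| .
\end{equation}
\end{lemma}
\begin{proof}
Fix a site within distance $5s$ of $\Gamma$ and take it as the origin. A \emph{wall} is a good configuration for which $M\coloneqq|\psi(0)|>0$ and
\[
|\psi|\leq s^{-3}M\quad\text{on }Z\coloneqq\{a\in\{1,2\},\ 0\leq b\leq4s,\ |y|\leq2\}.
\]
For a wall, \eqref{eq:diag} with $a=1$ gives $M/2\leq|\psi(0,b,0)|\leq2M$ for all even $b\in[0,4s]$. Consider the sites $z_i\coloneqq(0,b_i,0)$, where $b_i\coloneqq s+2i\ell^3$ and $1\leq i\leq\ell$. We claim that two walls that agree outside these sites satisfy $|V_{z_i}-V'_{z_i}|<\kappa$ for all $i$. Here primes refer to the second wall.

By symmetry assume $M\geq M'$. Then
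\[
\psi'-\psi=\sum_j(V_{z_j}-V'_{z_j})\psi(z_j)\,g'(\cdot,z_j)
\]
is at most $2s^{-3}M$ in modulus on $Z$. Suppose that $|V_{z_i}-V'_{z_i}|\geq\kappa$, and consider the window $|b-b_i|\leq\ell^3$. There the terms $j\neq i$ add up to $O(M\ell e^{\ell-\ell^2/2})$. Hence $\zeta\coloneqq g'(\cdot,z_i)$ is $O(s^{-3})$ on the part of $Z$ in the window. By decay it is also $O(s^{-3})$ where $|b-b_i|\geq\ell^3-2$.

Iterate \eqref{eq:diag} with $a=1$ and $|y|\leq1$, starting from an end of the window. This gives $\zeta(0,b,y)=O(\ell^3s^{-3})$ for $|y|\leq1$ throughout the window. Next iterate \eqref{eq:diag} with $a=0$ and $y=0$, from both ends towards $z_i$. This gives $\zeta(-1,b_i\pm1,0)=O(\ell^6s^{-3})$. Thus $\zeta=O(\ell^{-6})$ at $z_i$ and at all its neighbours. This contradicts $((B+V'-\lambda)\zeta)(z_i)=1$, and the claim follows.

Condition on the configuration outside $\{z_1,\dots,z_\ell\}$. By the claim and \eqref{eq:generic}, a wall has probability at most $(1-\kappa)^\ell$, which is negligible. The same argument applies after changing the sign of $a$ or $b$, or exchanging them. So it is likely that the configuration is good and that there is no wall at any of these sites, in any orientation.

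On this event we can move from $x$ so that $a$ changes by $1$ or $2$ and $b$ by at most $4s$, both in prescribed directions, losing at most a factor $s^{3}$. We then make a second move with the roles of $a$ and $b$ exchanged. In total, each of $a$ and $b$ changes by an amount in $[1,5s]$, with prescribed sign. Choosing the signs towards $w$ gives \eqref{eq:steer}.
\end{proof}

The \emph{block} with centre $w$ is $\mathcal B_w\coloneqq\{x:[x-w]\vee|y-y_w|\leq S\}$, where $y_w$ is the $y$-coordinate of $w$. The \emph{depth} of $x\in\mathcal B_w$ is $S-([x-w]\vee|y-y_w|)$. We call $w$ \emph{marginal} if $\mathcal B_w\subset\Gamma$,
\[
e^{\ell^5-\ell}\leq\max_{\mathcal B_w}|\psi|\leq e^{\ell^5},
\]
and the maximum is attained at a site with $y=y_w$.

\begin{lemma}\label{lem:marginal}
It is likely that there are at least $n^{1/3}/(30S)$ marginal sites at mutual distance at least $30S$.
\end{lemma}
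\begin{proof}
We work on the events in Proposition \ref{prop:smooth} and Lemma \ref{lem:steer}. By reflection, suppose that $|\psi(x)|\geq e^{\sqrt n}$ for some $x$ with $x_1>r$. The equation at $x+(1,0,\dots,0)$ yields a site whose first coordinate is larger by $1$ or $2$, and where $|\psi|\geq c|\psi(x)|$. Repeating this, we find $x^*$ with $x_1^*\geq r+n^{1/3}$ and $|\psi(x^*)|\geq e^{\sqrt n/2}$.

For $p\in\Z^2$ let $\Phi(p)\coloneqq\max\{|\psi(x)|:[x-p]\leq S\}$, with no restriction on $y$. If $\Phi(p)\geq1$ and $p_1\geq r+n^{1/3}$, then \eqref{eq:steer}, applied to a maximizer, gives $\Phi(p')\geq s^{-6}\Phi(p)$ for all neighbours $p'$ of $p$. Hence $\Phi(x_1^*,x_2^*+j)\geq e^{\sqrt n/3}$ for $0\leq j\leq n^{1/3}$. From each of these points, increase $p_1$ until $\Phi(p)\leq e^{\ell^5}$ for the first time. Then $\Phi(p)\geq s^{-6}e^{\ell^5}$. Completing $p$ by the $y$-coordinate of a maximizer gives a marginal site. Now let $j$ run through the multiples of $30S$.
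\end{proof}

\subsection{Resampling one block}
For $\mathcal B_w\subset\Gamma$, let $X_w$ be the value of $X$ after the configuration on $\mathcal B_w$ has been resampled.

\begin{lemma}\label{lem:block}
It is likely that, for all marginal $w$ and all $1\leq|\xi|\leq4$,
\[
\big|\E[e^{\ii\xi X_w}\mid\omega]\big|\leq1-n^{-1/10}.
\]
\end{lemma}
\begin{proof}
The idea is to find a site whose influence on $X_w$ is small but at least $n^{-o(1)}$. The bound $|g(x,x)|\leq e^\ell$ is too weak for this. A resampled block, however, is typical at a much smaller scale.

We put hats on quantities in the resampled configuration, and set $\ell_1\coloneqq\lceil(\log S)^{2/\beta}\rceil$, so that $e^{\ell_1}=n^{-o(1)}$. Call the resampled configuration \emph{fine} if it is good, it lies in the event of Lemma \ref{lem:steer}, and all $\ell_1$-cubes in $\mathcal B_w$ are good at $\lambda$. It has the same law as $\omega$. By Markov's inequality for the first two conditions and Proposition \ref{prop:msa} for the third, it is likely that $\omega$ is good and
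\[
\P(\text{not fine}\mid\omega)\leq S^{-2d}\quad\text{for all }w .
\]
Fix such an $\omega$ and a marginal $w$.

Consider a fine configuration, and let $x\in\mathcal B_w$ have depth at least $\ell^3$. On the cube of radius $\ell^2$ around $x$, the operator is $\ell_1$-regular at $\lambda$ by Lemma \ref{lem:paste}. The resolvent identity gives
\begin{equation}\label{eq:tame}
|\hat g(x,x)|\leq e^{\ell_1}+C\ell^{2d}e^{\ell_1-\ell^2/\ell_1}e^\ell\leq2e^{\ell_1}.
\end{equation}
We claim that there is such a site $x$ with
\begin{equation}\label{eq:level}
s^{-6}e^{-\ell_1}\leq|\hat\psi(x)|\leq e^{-\ell_1}.
\end{equation}
Let $W\coloneqq\hat V-V$ and $M\coloneqq\max_{\mathcal B_w}|\psi|$. From $\hat\psi=\psi-\hat gW\psi$ we get $\max_{\mathcal B_w}|\hat\psi|\leq e^{2\ell}M$. Cutting off $\hat\psi$ at the outermost sites of the block, as in \eqref{eq:tail}, we deduce
\begin{equation}\label{eq:depth}
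|\hat\psi|\leq\exp\big(\ell^5+C\ell-k/(2\ell)\big)\quad\text{at all sites of depth at least }k .
\end{equation}
Next evaluate $\psi=\hat\psi+gW\hat\psi$ at a maximizer of $|\psi|$ with $y=y_w$. This shows that there is a site $x^0\in\mathcal B_w$, within distance $\ell^3$ of the maximizer, with $|\hat\psi(x^0)|\geq e^{-2\ell}M$. Apply \eqref{eq:steer} repeatedly to $\hat\psi$, starting from $x^0$, to obtain sites $x^k$ for $k\leq\ell^7$. Their $y$-coordinates stay within $S/2$ of $y_w$, so $x^k$ lies in $\mathcal B_w$ and has depth at least $k$. For $k\leq\ell^3$ we have $|\hat\psi(x^k)|\geq s^{-6k}e^{\ell^5-3\ell}\geq1$. For $k=\ell^7$ we have $|\hat\psi(x^k)|\leq e^{-\ell_1}$ by \eqref{eq:depth}. The first $x^k$ with the latter property satisfies \eqref{eq:level}.

Resample this site $x$ once more, so that $\hat V_x$ changes by $v$ and $\hat g$ becomes $\hat g'$. Then $X_w$ changes by
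\[
-\frac{v\hat\psi(x)^2}{1+v\hat g(x,x)}=-v\hat\psi(x)^2\big(1-v\hat g'(x,x)\big).
\]
Suppose that $|v|\geq\kappa$ and that the new configuration is also fine. By \eqref{eq:tame} and \eqref{eq:level}, the modulus of this change lies in $[e^{-4\ell_1},1/4]$. Let $F\coloneqq e^{\ii\xi X_w}$, and let $F^x$ be its value after resampling $x$. Conditionally on $\omega$, we obtain
\[
\sum_{x\in\mathcal B_w}\E|F-F^x|^2\geq\tfrac14e^{-8\ell_1}\big(\kappa(1-S^{-2d})-|\mathcal B_w|S^{-2d}\big)\geq ce^{-8\ell_1}.
\]
Each term on the left is at most $2\operatorname{Var}F=2(1-|\E F|^2)$. Hence $1-|\E F|^2\geq cS^{-d}e^{-8\ell_1}=n^{-o(1)}$.
\end{proof}

\subsection{Resampling many blocks: proof of Proposition \ref{prop:smooth}}
The marginal sites depend on $\omega$, so resampling their blocks would change its law. We therefore select blocks by a rule that is almost unaffected by the resampling.

\emph{Step 1: selection.} Mark each $w$ with $\mathcal B_w\subset\Gamma$ independently with probability $S^{-d}$. Let $\mathcal W$ be the set of marked sites with no other mark within distance $10S$. Their blocks are at mutual distance at least $8S$. Let $\theta$ be uniform on $[e^{2\ell^5},2e^{2\ell^5}]$, and let $\omega^\circ$ and $\omega^*$ be copies of $\omega$. All these objects are independent.

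For $w\in\mathcal W$, let $\psi^w$ be the function $\psi$ computed with $\omega^\circ$ in place of $\omega$ on $\mathcal B_w$. Set
\[
Y_w(\omega)\coloneqq\max_{\mathcal B_w}|\psi^w|,\qquad J(\omega)\coloneqq\{w\in\mathcal W:Y_w(\omega)\leq\theta\}.
\]
Let $\hat\omega$ equal $\omega^*$ on the blocks of $J=J(\omega)$ and $\omega$ elsewhere. We also use $\omega^*$ to define $X_w$.

It is likely that $\omega$ is good, and remains good when it is replaced on any one block by $\omega^\circ$ or $\omega^*$. An $\ell$-cube meets at most one block of $\mathcal W$. So, on this event, the configuration remains good under any number of such replacements on blocks of $\mathcal W$. The estimates below hold on this event.

\emph{Step 2: the law is almost preserved.} By the resolvent identity, $Y_w(\omega)$ and $\max_{\mathcal B_w}|\psi|$ agree up to a factor $e^{2\ell}$, and $|\psi^w-\psi|\leq Y_w(\omega)$ on all other blocks. In particular, $|\psi^w|\leq e^{2\ell}\theta+Y_w(\omega)$ on the blocks of $J\setminus\{w\}$. The configurations that define $Y_w(\omega)$ and $Y_w(\hat\omega)$ differ only on these blocks. Since $S/\ell=\ell^7$, another use of the resolvent identity gives
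\[
|Y_w(\hat\omega)-Y_w(\omega)|\leq e^{-\ell^7}(\theta+Y_w(\omega)).
\]
Thus $J(\hat\omega)=J(\omega)$ unless $|Y_w(\omega)-\theta|\leq3e^{-\ell^7}\theta$ for some $w$. As $\theta$ is independent of the $Y_w(\omega)$, the event $J(\hat\omega)=J(\omega)$ is likely.

Given $\mathcal W$, $\theta$ and $\omega^\circ$, and for any set $J_0$, the law of $(\omega,\hat\omega)$ restricted to $\{J(\omega)=J(\hat\omega)=J_0\}$ is symmetric. Indeed, on this event $\hat\omega$ is obtained by resampling a fixed set of sites. Summing over $J_0$, we see that the total variation distance between the laws of $\omega$ and $\hat\omega$ is negligible.

\emph{Step 3: additivity.} Write $\hat V-V=W=\sum_{w\in J}W_w$, with $W_w$ supported on $\mathcal B_w$. Let $g_w$ be the Green function after resampling only $\mathcal B_w$. Then
\[
X(\hat\omega)-X=-\langle\psi,W\psi\rangle+\langle W\psi,\hat gW\psi\rangle,\qquad
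X_w-X=-\langle\psi,W_w\psi\rangle+\langle W_w\psi,g_wW_w\psi\rangle .
\]
We have $|\psi|\leq e^{2\ell}\theta$ on the blocks of $J$. The entries of $\hat g$ between different blocks are at most $e^{-7\ell^7}$. So are the entries of $\hat g-g_w=-\hat g(W-W_w)g_w$ within $\mathcal B_w$. Therefore
\[
X(\hat\omega)=X+D+O(e^{-\ell^7}),\qquad D\coloneqq\sum_{w\in J}(X_w-X),\qquad|D|\leq e^{\ell^6}.
\]
Since $f'\in L^1$, it remains to show that $\|\law(X+D)*f\|_{L^1}$ is negligible.

\emph{Step 4: conclusion.} Condition on $\mathcal H\coloneqq\sigma(\omega,\omega^\circ,\mathcal W,\theta)$. Then $X$ is fixed and the summands of $D$ are independent. Given $\omega$, the sites of Lemma \ref{lem:marginal} belong to $\mathcal W$ independently, each with probability at least $cS^{-d}$. Those that do belong to $J$, because $e^{2\ell+\ell^5}\leq\theta$. Hence it is likely that $J$ contains at least $n^{1/4}$ marginal sites. By Lemma \ref{lem:block}, it is likely that
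\[
\sup_{1\leq|\xi|\leq4}\big|\E[e^{\ii\xi D}\mid\mathcal H]\big|\leq e^{-n^{1/10}}.
\]
On this event, we use Fourier inversion on $[-2e^{\ell^6},2e^{\ell^6}]$ and the decay of $f$ outside it, to get
\[
\|\law(D\mid\mathcal H)*f\|_{L^1}\leq Ce^{\ell^6-n^{1/10}}+C\,\P(|D|>e^{\ell^6}\mid\mathcal H)+Ce^{-\ell^6}.
\]
The expectation of the right-hand side is negligible. \qed

\section{Absolute continuity: proof of Theorem \ref{thm:main}}

We keep the scales \eqref{eq:scales}, let the whole configuration be random again, and set $\eta\coloneqq2^{-n}$. We fix compact intervals $I_0\subset I_1\subset I_2\subset I$, each in the interior of the next. Theorem \ref{thm:main} follows from the next estimate.

\begin{prop}\label{prop:detail}
The norm $\|\bar\mu*f_\eta\|_{L^1(I_0)}$ is negligible.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $f_\eta=\phi_{\eta/2}-\phi_\eta$. So $\bar\mu*\phi_{2^{-n}}$ converges in $L^1(I_0)$ to a function $\varrho$, with negligible error. It also converges weakly to $\bar\mu$. Hence $\varrho$ is the density of $\bar\mu$ on the interior of $I_0$. Since $\|(\bar\mu*\phi_\eta)'\|_{L^1}\leq C/\eta$, choosing $\eta\asymp\sqrt h$ gives \eqref{eq:modulus}.

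Let $\mathbf v\perp\e$ be a unit eigenvector of $T_0$ with eigenvalue $\lambda_0$. Then $(H-\lambda_0)\delta_0\mathbf v=\langle\varphi_0,\mathbf v\rangle\delta_0\e$. So, on $I$, the spectral measure at $\delta_0\mathbf v$ is at most $(K/\kappa)^2\mu$. Hence $\nu\leq C\bar\mu$ on $I$.
\end{proof}

To prove Proposition \ref{prop:detail}, we first reduce to simple eigenvalues in finite volume. For each of them we reveal the configuration in a growing slab until the eigenvalue is known to a precision somewhat coarser than $\eta$. Its remaining fluctuation is then of the form treated in Proposition \ref{prop:smooth}.

\subsection{Reduction to simple eigenvalues}
Let $\Pi_\epsilon$ be the Poisson kernel of width $\epsilon\in(0,1]$, and let $\mu_{\Lambda'}$ be the spectral measure of $H_{\Lambda'}$ at $\delta_0\e$. If $\Lambda'=[-L,L]^d\cap\Z^d\subset\Lambda''\subset\Z^d$ and $L$ is large, then
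\begin{equation}\label{eq:local}
\E\|(\mu_{\Lambda''}-\mu_{\Lambda'})*\Pi_\epsilon\|_{L^1(I)}\leq C\epsilon^{-1}e^{-L^\beta}.
\end{equation}
To see this, compare the two Green functions at $E+\ii\epsilon$. Use the resolvent identity if $\Lambda'$ is good at $E$, and the trivial bound $2/\epsilon$ together with Proposition \ref{prop:msa} otherwise.

We can write $f_\eta=k_\eta*\Pi_\eta$ with a fixed Schwartz function $k$. By \eqref{eq:local} for $\Lambda\subset\Z^d$, it therefore suffices to prove Proposition \ref{prop:detail} with $\E[\mu_\Lambda]$ in place of $\bar\mu$. Set
\[
R\coloneqq\ell^{2/\beta},\qquad\Xi\coloneqq[-R,R]^d\cap\Z^d,\qquad t\coloneqq\ell R^d,\qquad\mathcal E\coloneqq\sigma(H_\Xi)\cap I_2 .
\]
The numbers $R$ and $t$ are bounded by powers of $\log n$. We claim that
\begin{equation}\label{eq:near}
\E\big[\mu_\Lambda(\{\lambda\in I_1:\dist(\lambda,\mathcal E)>e^{-2\ell}\})\big]\quad\text{is negligible}.
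\end{equation}
Indeed, let $\epsilon=e^{-3\ell}$ and $O=\{E\in I:\dist(E,\sigma(H_\Xi))>e^{-2\ell}/2\}$. The mass in \eqref{eq:near} is at most $2\int_O\mu_\Lambda*\Pi_\epsilon$, while $\int_O\mu_\Xi*\Pi_\epsilon\leq Ce^{-\ell}$. Now apply \eqref{eq:local} to $\Xi\subset\Lambda$.

For $r\geq r_0\coloneqq\lceil n^{3/4}\rceil$, we now let $U_r\coloneqq\{x\in\Lambda:|x_1|\leq r\}$. We define $H^r$ and $\tilde H^r$ by \eqref{eq:hybrid} with these sets, and put $\mathcal F_r\coloneqq\sigma(\omega',\omega|_{U_r})$. We use the index $\infty$ when $U_r=\Lambda$, so that $H^\infty=H_\Lambda$. Let $\Omega_r\in\mathcal F_r$ be the event that, for every $E\in\mathcal E$,
\begin{enumerate}
\item all $\ell$-cubes in $\Lambda$ are good at $E$ for the configuration of $\tilde H^r$;
\item the eigenvalues of $H^r$ within $e^{-\ell}/2$ of $E$ are simple and $e^{-t^m}$-separated.
\end{enumerate}
Conditionally on $\omega|_\Xi$, the set $\mathcal E$ is fixed, the configuration of $\tilde H^r$ is i.i.d., and that of $H^r$ is i.i.d.\ outside $\Xi$. We apply Proposition \ref{prop:msa} for the first condition. For the second we apply Proposition \ref{prop:sep} with $\rho_0=e^{-\ell}$ and a further independent copy of the configuration; its event $\mathcal G$ is controlled by Proposition \ref{prop:msa} and Lemma \ref{lem:paste}. For $\Omega\coloneqq\bigcap_r\Omega_r$ this gives
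\begin{equation}\label{eq:Omega}
\P(\Omega^c)\leq n^Ce^{-(\log n)^2}.
\end{equation}

\subsection{Dependence of an eigenvalue on the exterior of a slab}
Set $\varepsilon\coloneqq e^{-n^{2/3}}$ and let $\chi_r$ be the indicator of $U_r$. The commutator $[H_\Lambda,\chi_r]$ does not depend on the configuration. It involves only $\e$-components on the layers $|x_1|\in\{r,r+1\}$, and
\begin{equation}\label{eq:comm}
\|[H_\Lambda,\chi_r]\psi\|^2=\|\psi\|_r^2+\|\psi\|_{-r-1}^2
\end{equation}
as long as $U_r\neq\Lambda$.

\begin{lemma}\label{lem:pert}
Let $r',r''\geq r\geq r_0$ and assume $\Omega_{r'}\cap\Omega_{r''}$. Let $\psi$ be a real normalized eigenfunction of $H^{r'}$ whose eigenvalue $\lambda$ satisfies $\dist(\lambda,\mathcal E)\leq e^{-\ell}/4$. Set
\[
u\coloneqq[H_\Lambda,\chi_r]\psi,\qquad\zeta\coloneqq\chi_r\psi-\tilde G^{r''}(\lambda)u .
\]
Then $\|u\|\leq\varepsilon^2$, and $H^{r''}$ has a normalized eigenfunction $\psi''$, with eigenvalue $\lambda''$, such that
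\begin{gather}
|\lambda''-\lambda|\leq\varepsilon,\qquad\|\psi''-\psi\|\leq e^{C\ell}\|u\|,\qquad\big\|\psi''-\zeta/\|\zeta\|\big\|\leq\varepsilon\|u\|,\label{eq:vec}\\
\lambda''=\lambda+\langle\chi_r\psi,u\rangle-\langle u,\tilde G^{r''}(\lambda)u\rangle+O(\varepsilon\|u\|^2).\label{eq:val}
\end{gather}
\end{lemma}
\begin{proof}
Both $\tilde H^{r'}$ and $\tilde H^{r''}$ are $\ell$-regular at $\lambda$. From $\psi=-\tilde G^{r'}W_\Xi\psi$ we get
\begin{equation}\label{eq:loc}
|\psi(x)|\leq e^{C\ell-\dist(x,\Xi)/\ell},\qquad\|\mathbf 1_\Xi\psi\|\geq e^{-C\ell}.
\end{equation}
In particular $\|u\|\leq\varepsilon^2$. Moreover $(1-\chi_r)\psi=-\tilde G^{r'}u$, so that $\|\zeta-\psi\|\leq e^{C\ell}\|u\|$.

Write $\tilde G=\tilde G^{r''}(\lambda)$. The two configurations agree on $U_r$, so $(H^{r''}-\lambda)\chi_r\psi=u$. Hence
\begin{gather*}
(H^{r''}-\lambda)\zeta=-W_\Xi\tilde Gu,\\
\langle\zeta,(H^{r''}-\lambda)\zeta\rangle=\langle\chi_r\psi,u\rangle-\langle u,\tilde Gu\rangle+\langle\tilde Gu,W_\Xi\tilde Gu\rangle .
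\end{gather*}
By regularity, $\|\mathbf 1_\Xi\tilde Gu\|\leq\varepsilon^2\|u\|$. So $H^{r''}$ has an eigenvalue $\lambda''$ within $C\varepsilon^2\|u\|$ of $\lambda$. It is simple, and all other eigenvalues are at distance at least $e^{-t^m}/2$ from $\lambda$. Expand $\zeta/\|\zeta\|$ in eigenfunctions. This shows that it is within $Ce^{t^m}\varepsilon^2\|u\|$ of $\psi''$, and that its Rayleigh quotient is within $Ce^{t^m}\varepsilon^4\|u\|^2$ of $\lambda''$. The claims follow, because $e^{t^m}=o(1/\varepsilon)$, $\|\zeta\|=1+O(e^{C\ell}\varepsilon^2)$, and the last displayed expression is $O(e^{C\ell}\|u\|^2)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:detail}}
Enumerate the eigenvalues of $H^{r_0}$ within $e^{-\ell}/8$ of $\mathcal E$ as $\lambda_1,\lambda_2,\dots$. There are at most $N|\Lambda|$ of them. Let $q_j\leq1$ be the mass of $\lambda_j$ under the spectral measure of $H^{r_0}$ at $\delta_0\e$. On $\Omega_{r_0}\cap\Omega_r$, Lemma \ref{lem:pert} gives a unique eigenvalue $\lambda_j^r$ of $H^r$ within $\varepsilon$ of $\lambda_j$. We denote its real normalized eigenfunction by $\psi_j^r$. By separation, on $\Omega$ the eigenvalues $\lambda_j^\infty$ are distinct, and the lemma always relates eigenvalues with the same index $j$. Applied with $r'=\infty$ and $r''=r=r_0$, it also shows that every eigenvalue of $H_\Lambda$ within $e^{-2\ell}$ of $\mathcal E$ is one of the $\lambda_j^\infty$. Finally, $\mu_\Lambda(\{\lambda_j^\infty\})=q_j+O(\varepsilon)$.

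In view of \eqref{eq:near} and \eqref{eq:Omega}, it therefore suffices to show that
\begin{equation}\label{eq:goal}
\big\|\E\big[\mathbf 1_\Omega\,q_j\,f_\eta(\,\cdot-\lambda_j^\infty)\big]\big\|_{L^1}\quad\text{is negligible, uniformly in }j .
\end{equation}
Here and below we restrict to the $\mathcal F_{r_0}$-measurable event that $\lambda_j$ exists.

Fix $j$ and set $u^r\coloneqq[H_\Lambda,\chi_r]\psi_j^r$. Let $r_*$ be the first $r\geq r_0$ at which $\Omega_r$ fails or $\|u^r\|\leq\sqrt\eta\,e^{2\sqrt n}$. This is a stopping time. On $\Omega$ we have
\[
\|u^{r_0}\|\geq e^{-Cr_0},\qquad\|u^r\|\leq e^{C\ell-(r-R)/\ell},
\]
by \eqref{eq:loc}, \eqref{eq:comm} and \eqref{eq:transfer}. Hence $r_0<r_*\leq n\ell$. The second bound in \eqref{eq:vec}, with $r''=r$, gives
\begin{equation}\label{eq:lower}
\|u^r\|\leq e^{C\ell}\big\|[H_\Lambda,\chi_r]\psi_j^{r'}\big\|\quad\text{for all }r'\geq r .
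\end{equation}
For $r'=r+1$, together with \eqref{eq:transfer}, this yields $\|u^{r+1}\|\geq e^{-C\ell}\|u^r\|$. Thus, on $\Omega$,
\begin{equation}\label{eq:size}
\sqrt\eta\,e^{2\sqrt n-C\ell}\leq\|u^{r_*}\|\leq\sqrt\eta\,e^{2\sqrt n}.
\end{equation}

Let $\lambda\coloneqq\lambda_j^{r_*}$ and let $E\in\mathcal E$ be closest to $\lambda$. Let $u$ be the $\e$-component of $\eta^{-1/2}u^{r_*}$, restricted to $|x|\leq n^2$. By \eqref{eq:loc}, the discarded part has norm at most $\eta^{10}$. These objects are $\mathcal F_{r_*}$-measurable. Let $g$ be the scalar Green function \eqref{eq:schur} of $\tilde H^\infty$ at $\lambda$, and let $X\coloneqq\langle u,gu\rangle$. On $\Omega$, \eqref{eq:val} and \eqref{eq:size} give
\begin{equation}\label{eq:final}
\lambda_j^\infty=\lambda_*-\eta X+O\big(\eta\,\varepsilon e^{4\sqrt n}\big)
\end{equation}
for an $\mathcal F_{r_*}$-measurable $\lambda_*$. The factor $\varepsilon e^{4\sqrt n}$ is negligible.

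We check the hypotheses of Proposition \ref{prop:smooth}. Conditionally on $\mathcal F_{r_*}$, the configuration of $\tilde H^\infty$ is fixed on $U_{r_*}$ and i.i.d.\ outside. On $\Omega$, all its $\ell$-cubes are good at $E$. By \eqref{eq:lower} with $r'=\infty$ and \eqref{eq:transfer}, the $\e$-component of $\psi_j^\infty$ has norm at least $e^{-C\ell}\|u^{r_*}\|$ on the layers $|x_1|\in\{r_*+1,r_*+2\}$. Now use the last bound in \eqref{eq:vec} with $r=r'=r_*$ and $r''=\infty$, where $\zeta=-\tilde G^\infty(\lambda)u^{r_*}$ outside $U_{r_*}$. With \eqref{eq:size}, it shows that $\max_{|x_1|>r_*}|(gu)(x)|\geq e^{\sqrt n}$ on $\Omega$.

Thus Proposition \ref{prop:smooth} applies conditionally on $\mathcal F_{r_*}$ whenever $\P(\Omega^c\mid\mathcal F_{r_*})\leq e^{-(\log n)^{3/2}}$. By \eqref{eq:Omega} and Markov's inequality, this condition fails with negligible probability. When it holds, since $f$ is even,
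\[
\big\|\E\big[f_\eta(\,\cdot-\lambda_*+\eta X)\mid\mathcal F_{r_*}\big]\big\|_{L^1}=\|\law(X\mid\mathcal F_{r_*})*f\|_{L^1}
\]
is negligible. As $q_j$ is $\mathcal F_{r_*}$-measurable, this together with \eqref{eq:final} and \eqref{eq:Omega} proves \eqref{eq:goal}. \qed

\section{Verifying the criterion: proofs of Theorems \ref{thm:edge}, \ref{thm:strong} and \ref{thm:sprinkled}}

We use the Combes--Thomas estimate (see \cite{AW15}): if $\dist(z,\sigma(H_\Lambda))\geq\epsilon$ with $\epsilon\in(0,1]$, then
\[
\|G_\Lambda(x,y;z)\|\leq2\epsilon^{-1}e^{-c\epsilon|x-y|},\qquad c=c(d).
\]
It holds for our model because conjugation by $e^{c\epsilon|\cdot-y|}$ affects only the hopping term, and changes it by at most $\epsilon/2$ in norm. In particular, for large $L$, an $L$-cube $\Lambda$ is good at $E$ as soon as $\dist(E,\sigma(H_\Lambda))\geq L^{-1/4}$. The next lemma is a standard Lifshitz tail argument.

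\begin{lemma}\label{lem:edge}
Let $E_*$ be generic. Suppose that $|V_0(E_*)-E_*|\geq2d$ almost surely, with strict inequality with positive probability. Then $\nu$ is absolutely continuous in a neighbourhood of $E_*$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be an $L$-cube, $\epsilon\coloneqq L^{-1/4}$ and $I\coloneqq[E_*-\epsilon,E_*+\epsilon]$. For large $L$, this interval is $(K,\kappa)$-generic with $K$ and $\kappa$ independent of $L$. Set $w_x\coloneqq|V_x(E_*)-E_*|-2d\geq0$, and choose $c_0>0$ with $\P(w_0\geq c_0)\geq c_0$. Tile $\Z^d$ by $k$-cubes, where $k\coloneqq\lfloor L^{1/(5d+5)}\rfloor$. Outside an event of probability $L^d(1-c_0)^{k^d}\leq L^{-\gamma}$, every tile that meets $\Lambda$ contains a site with $w_x\geq c_0$. Joining the other sites of the tile to it by paths, we get for all real $F$ supported in $\Lambda$
\[
\langle F,(2d-B+w)F\rangle\geq ck^{-d-1}\|F\|^2\geq cL^{-1/5}\|F\|^2 .
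\]
Suppose that $H_\Lambda\psi=\lambda\psi$ with $|\lambda-E_*|\leq2\epsilon$, and let $F\coloneqq|\langle\e,\psi\rangle|$. The eigenvalue equation gives $(2d+w-C\epsilon)F\leq BF$. So the left-hand side above is at most $C\epsilon\|F\|^2$, which for large $L$ forces $F=0$ and $\psi=0$. Hence $\Lambda$ is good at every $E\in I$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
Every energy is generic. Let $E_*\in\partial\Sigma$. Then $|V_0-E_*|\geq2d$ almost surely. If equality held almost surely, then $V_0$ would take both values $E_*\pm2d$, and $E_*$ would be an interior point of $\Sigma$. So Lemma \ref{lem:edge} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
Let $C_0\coloneqq\gamma+d+1$, $K'\coloneqq K+2d+1$ and $L_0\coloneqq\lceil\log K'\rceil$. For large $K$, the interval $I=[-K',K']$ is $(K',1/2)$-generic and $L_0\geq L_*$. Let $E\in I$ and let $\Lambda$ be an $L_0$-cube. The probability that $|V_x-E|\leq2d+1$ for some $x\in\Lambda$ is at most
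\[
(2d+1)L_0^d(\log K)^{-C_0}\leq L_0^{-\gamma}.
\]
Otherwise $\dist(E,\sigma(H_\Lambda))\geq1$, and $\Lambda$ is good at $E$. Theorem \ref{thm:main} applies, and $\Sigma$ lies in the interior of $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sprinkled}]
Let the attached graphs have at most $M$ vertices and set $N=M+1$. Take $v_x=0$, let $T_x$ be the adjacency matrix of $\mathrm G^x$, and let $\varphi_x$ be the indicator of the vertices joined to $x$. Fill the unused coordinates with decoupled diagonal entries $2d+M+1$, a value outside $\Sigma$. Away from this value, $\nu$ is a constant multiple of the density of states of the sprinkled lattice constructed in \cite[Theorem 2.1]{KP26}.

Write $r\coloneqq-V_0$. This random rational function has finitely many realizations, and it is nondecreasing between its poles. By \cite[Theorem 2.15]{KP26}, away from the finite set of eigenvalues of the attached graphs, $\Sigma$ coincides with
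\[
\{\lambda\in\R:\P(|\lambda+r(\lambda)|\leq2d)>0\}.
\]
Let $E_*\in\partial\Sigma$ be generic. Then $|E_*+r(E_*)|\geq2d$ almost surely. If equality held almost surely, both signs would occur. As $\lambda+r(\lambda)$ is strictly increasing, $E_*$ would then be an interior point of $\Sigma$. So Lemma \ref{lem:edge} applies.

It remains to see that $\max\Sigma$ is generic. Let $\lambda_0$ be the largest eigenvalue of a nonempty attached graph that occurs with positive probability. By the Perron--Frobenius theorem it has an eigenvector that is not orthogonal to $\varphi_0$. Hence $\lambda+r(\lambda)$ increases from $-\infty$ to $\infty$ on $(\lambda_0,\infty)$, and $\max\Sigma>\lambda_0$. At the energy $\max\Sigma$ we therefore have $r<0$ for nonempty attached graphs, while $r=0$ for the empty one. Both cases have positive probability.
\end{proof}

\appendix
\section{List of symbols}\label{sec:symbols}
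\begin{center}
\begin{tabular}{@{}lll@{}}
\toprule
\textbf{Symbol}&\textbf{Description}&\textbf{Defined in}\\
\midrule
$\nu$, $\bar\mu$&Density of states; expected spectral measure at $\delta_0\e$&Sec.~1.1\\
$G_\Lambda$, $g_\Lambda$, $V_x(z)$&Green function; its scalar part; effective potential&Sec.~1.1\\
$p_\ell(E)$&Probability that an $\ell$-cube is not good&Sec.~2.3\\
$\Xi$, $U_k$, $H^k$, $\tilde H^k$&Small set; revealed slabs; hybrid operators&Secs.~3.1, 5.1\\
$m$, $\alpha$, $\beta$, $\gamma$&Exponents depending only on $d$&Secs.~3.1, 3.2\\
$\ell$, $s$, $S$&Polylogarithmic length scales&Sec.~4\\
$f$&Test function with frequencies $1\leq|\xi|\leq4$&Sec.~4\\
$X$, $\mathcal B_w$&The form $\langle u,gu\rangle$; block with centre $w$&Sec.~4\\
$\eta$&Energy resolution $2^{-n}$&Sec.~5\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
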